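\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb, a4wide, hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{claim}[thm]{Claim}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\vol}{\mathrm{vol}}

\begin{document}

\title[Multiplicities on hyperbolic manifolds]{Eigenvalue multiplicities, rooted trees and closed hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every dimension $n\geq 3$, each finite sequence of positive integers is the sequence of multiplicities of the first positive Laplace eigenvalues of a closed hyperbolic $n$-manifold. This solves a problem posed by Mukherjee. In dimension three, the multiplicities on coexact $1$-forms can be prescribed at the same time. As the metric cannot be deformed, the coincidences between eigenvalues are forced by the symmetries of an auxiliary finite cover.
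\end{abstract}
\maketitle

A theorem of Colin de Verdi\`ere \cite{CdV} says that on a closed manifold of dimension at least three, any finite part of the Laplace spectrum can be prescribed by a suitable choice of metric; analogues for differential forms are due to Jammes \cite{Jam}. Multiplicities are the delicate point. They disappear under generic perturbations, and are obtained by a transversality argument in a family of metrics. Hyperbolic surfaces have enough moduli for arguments of this kind \cite{CC}, but in dimension $n\geq3$ Mostow rigidity leaves none.

Mukherjee \cite{Muk} recently showed that, if the topology and the scale are allowed to vary, any finite list of eigenvalues can be approximated in constant negative curvature. The eigenvalues produced there are simple, and the problem of realizing exact multiplicities when $n\geq 3$ is left open. We show that there is no constraint.

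\begin{thm}\label{main}
Let $n\geq3$ and let $m_1,\dots,m_k$ be positive integers.
\begin{enumerate}
\item There is a closed hyperbolic $n$-manifold on which the first $k$ distinct positive eigenvalues of the Laplacian on functions have multiplicities exactly $m_1,\dots,m_k$.
\item If $n=3$ and $m_1^*,\dots,m_k^*$ are further positive integers, it can be chosen so that in addition the first $k$ distinct eigenvalues on coexact $1$-forms have multiplicities exactly $m_1^*,\dots,m_k^*$.
\end{enumerate}
\end{thm}

On an oriented three-manifold, functions and coexact $1$-forms account for the positive Hodge spectrum in all degrees. For functions we can also control the position of the eigenvalues, while staying among the covers of one manifold. Recall that a group is \emph{large} if a subgroup of finite index surjects onto a non-abelian free group.

\begin{thm}\label{covers}
Let $M$ be a closed connected Riemannian manifold with large fundamental group. There is $c>0$ with the following property. Given $0<a_1<\dots<a_k<c$, positive integers $m_1,\dots,m_k$ and $\varepsilon>0$, there is a connected finite cover of $M$ whose spectrum in $(0,c)$ consists of $k$ eigenvalues $\mu_1<\dots<\mu_k$, where $|\mu_i-a_i|<\varepsilon$ and $\mu_i$ has multiplicity exactly $m_i$.
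\end{thm}

Closed hyperbolic manifolds with large fundamental group exist in all dimensions \cite{Lub}, and in dimension three every closed hyperbolic manifold is an example \cite{Ago}. Hence Theorem \ref{covers} implies the first part of Theorem \ref{main}. After rescaling, it gives the approximation theorem of \cite{Muk} with exact multiplicities. The error $\varepsilon$ cannot be removed, because there are only countably many closed hyperbolic manifolds of dimension at least three. The position of the first eigenvalue alone has been tuned by means of double covers in \cite{Mag,HP} for surfaces and in \cite{HPRT} for three-orbifolds.

Large multiplicities do not require much volume.

\begin{thm}\label{growth}
Let $M$ be as in Theorem \ref{covers}. There is $C>0$ such that for every prime $q$, some connected cover of $M$ of degree at most $Cq^2\log q$ has first positive eigenvalue of multiplicity $q-1$. In particular, for each $n\geq 3$ there are closed hyperbolic $n$-manifolds of arbitrarily large volume on which this multiplicity is at least $c_n\sqrt{\vol/\log\vol}$, with $c_n>0$.
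\end{thm}

The use of a finite group of isometries to force a multiple first eigenvalue goes back to Burger and Colbois \cite{BC}. To treat several eigenvalues, one could try a product of groups having irreducible representations of dimensions $m_1,\dots,m_k$. The trouble is that products of the corresponding eigenfunctions tend to have small energy too, and unwanted eigenvalues appear. We work instead with the automorphism group of a rooted tree. Its representations have the wrong dimensions, but this is corrected by passing to an intermediate cover, as in Sunada's method \cite{Sun}.

Consider the rooted tree whose vertices of depth $i\leq k$ are the strings $(y_1,\dots,y_i)$ with $0\leq y_j\leq m_j$. Let $T$ be its set of leaves and $G$ its group of root-preserving automorphisms. There is an orthogonal decomposition
\[
\R^T=V_0\oplus V_1\oplus\dots\oplus V_k
\]
into non-zero representations of $G$, in which $V_0\oplus\dots\oplus V_i$ is the space of functions of $(y_1,\dots,y_i)$. The orbit of a pair of leaves is determined by the length of their common initial segment, so $\mathrm{End}_G(\R^T)$ has dimension $k+1$. The $V_i$ are therefore irreducible and pairwise non-isomorphic. The main step is the following.

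\begin{claim}\label{treeclaim}
There is $c>0$, depending only on $M$, such that for all $a_i$, $m_i$ and $\varepsilon$ as in Theorem \ref{covers} there is a connected finite cover $M'\to M$, with a free action of $G$ by deck transformations, whose spectrum in $(0,c)$ consists of $\mu_1<\dots<\mu_k$, where $|\mu_i-a_i|<\varepsilon$ and the $\mu_i$-eigenspace is isomorphic to $V_i$.
\end{claim}

\begin{proof}[Proof of Theorem \ref{covers}]
Let $H\leq G$ be the subgroup fixing all vertices of the form $(0,\dots,0,y)$, at every depth. Two non-zero strings of length $i$ lie in the same $H$-orbit exactly when their first non-zero entries have the same position and the same value. Thus $H$ has $1+m_1+\dots+m_i$ orbits at depth $i$, and $\dim V_i^H=m_i$ for $i\geq 1$. The eigenfunctions of $M'/H$ are the $H$-invariant eigenfunctions of $M'$, so $M'/H$ is the required cover.
\end{proof}

\begin{remark}
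We do not determine the best constant $c$. In the second part of Theorem \ref{main} we control the multiplicities of the coexact eigenvalues but not their positions, and the manifolds have positive first Betti number.
\end{remark}

\textit{Plan of the paper.} In \S\ref{free} we relate the small eigenvalues of a cover to the underlying action of a free group. Claim \ref{treeclaim} is proved in \S\ref{proofclaim}. In \S\ref{coexact} we treat coexact $1$-forms and complete the proof of Theorem \ref{main}, and in \S\ref{affine} we replace the tree by an affine line to obtain Theorem \ref{growth}.

\section{The spectrum of covers defined by a free group}\label{free}

\subsection{Twisted Laplacians}
Fix a surjection $\varphi:\pi_1(M)\to F$ onto a free group with finite basis $S$. If $\pi_1(M)$ is large, such a surjection exists for any given rank after replacing $M$ by a finite cover. Let $\widetilde M$ be the corresponding connected $F$-cover, and normalize the Riemannian measure so that $M$ has mass one.

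Let $(\rho,\HH)$ be a finite-dimensional orthogonal representation of $F$. The Laplacian $\Delta$ acts on the maps $f:\widetilde M\to\HH$ with $f(wx)=\rho(w)f(x)$, whose $L^2$-norms $\|f\|$ are computed on a fundamental domain. If $\Omega$ is a finite $F$-set and $\HH=\R^\Omega$, this is the Laplacian on functions of the cover
\[
M_\Omega=F\backslash(\widetilde M\times\Omega).
\]
For $v\in \HH$ we put
\[
\E(v)=\sum_{s\in S}|\rho(s)v-v|^2.
\]
Fix a smooth compactly supported $\chi\geq0$ on $\widetilde M$ with $\sum_{w\in F}\chi(w^{-1}x)=1$. We pass between vectors and equivariant maps using the mutually adjoint operators
\[
Jv(x)=\sum_{w\in F}\chi(w^{-1}x)\rho(w)v,\qquad J^*f=\int_{\widetilde M}\chi f .
\]
The next lemma is a form of the comparison principle of Brooks and Burger \cite{Bro,Bur}.

\begin{lemma}\label{compare}
There is a constant $C$, independent of $\rho$, such that
\begin{gather}
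\|dJv\|^2\leq C\E(v),\qquad |v|-\sqrt{C\E(v)}\leq\|Jv\|\leq|v|,\label{up}\\
\E(J^*f)\leq C\|df\|^2,\qquad \|f\|^2\leq C\big(|J^*f|^2+\|df\|^2\big).\label{down}
\end{gather}
\end{lemma}

\begin{proof}
Let $D$ be a relatively compact fundamental domain. On $D$ we have
\[
Jv-v=\sum_w\chi(w^{-1}x)(\rho(w)v-v),
\]
where $w$ ranges over a fixed finite set, and $|\rho(w)v-v|$ is at most $\sqrt{\E(v)}$ times the word length of $w$. Moreover $|Jv(x)|\leq|v|$ by convexity. This gives \eqref{up}.

Next choose a compact connected smooth domain $D'$ containing $D$, the support of $\chi$, and the translates of this support by $S$. Let $\bar f$ be the mean of $f$ on $D'$. As finitely many translates of $D$ cover $D'$, the Poincar\'e inequality gives $\|f-\bar f\|_{L^2(D')}\leq C'\|df\|$. Since $\int\chi=1$, both $J^*f$ and $\rho(s)J^*f=\int\chi(s^{-1}x)f(x)$ differ from $\bar f$ by at most a constant times $\|df\|$. This gives \eqref{down}.
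\end{proof}

\subsection{Symmetries}
Suppose that a finite group $G$ acts orthogonally on $\HH$, commuting with $F$. It then acts on equivariant maps, and commutes with $\Delta$, $J$ and $J^*$.

\begin{lemma}\label{small}
For each $\kappa>0$ there are $\delta,\eta\in(0,1)$, independent of $\rho$ and $G$, with the following property. Let $U\subset\HH$ be a sum, possibly empty, of pairwise non-isomorphic irreducible representations $U_i$ of $G$, and suppose that
\[
\E(v)\geq\kappa|v|^2\quad\text{for all }v\perp U.
\]
Let $W$ be the sum of the eigenspaces of $\Delta$ with eigenvalue less than $\delta$. Then:
\begin{enumerate}
\item[(a)] $W$ is isomorphic to a subrepresentation of $U$;
\item[(b)] if $u\in U_i$ is a unit vector with $\E(u)\leq\eta$, then $W$ contains a copy of $U_i$, on which $\Delta$ is a scalar $\mu\leq\delta/2$. The restriction to $[0,\delta)$ of the spectral measure of $Ju$ is an atom at $\mu$, of mass at least $1/2$.
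\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\delta$ with $\delta^{-1}\geq C(C/\kappa+1)$. If $J^*f\perp U$, then \eqref{down} gives $\|df\|^2\geq\delta\|f\|^2$. Hence $J^*$, followed by the orthogonal projection to $U$, is injective on $W$. This proves (a).

By \eqref{up} we can choose $\eta$ so that $\|Ju\|^2\geq3/4$ and $\|dJu\|^2\leq\delta/8$. By Markov's inequality, the spectral measure of $Ju$ gives mass at least $1/2$ to $[0,\delta/2]$. The projection of $Ju$ to $W$ is therefore non-zero, and it lies in the $U_i$-isotypic part of $W$. This part is irreducible by (a), so the symmetric operator $\Delta$ is scalar on it.
\end{proof}

\subsection{Expanders}
We will use the following theorem of Kassabov.

\begin{thm}[\cite{Kas}]\label{kassabov}
There are $r\geq1$ and $\kappa_0\in(0,1)$ such that every symmetric group $S_N$ has generators $\sigma_1,\dots,\sigma_r$ with
\[
\sum_{j=1}^r|\sigma_jv-v|^2\geq\kappa_0|v|^2
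\]
for all $v$ of mean zero in the regular representation.
\end{thm}

The same inequality then holds for functions of mean zero on $\{1,\dots,N\}$. What matters for us is that every finite group embeds in $S_N$ for large $N$, while $r$ and $\kappa_0$ are absolute constants.

\section{Proof of Claim \ref{treeclaim}}\label{proofclaim}

Take $S=\{s_1,\dots,s_r,t\}$. The cover will consist of one expander for each leaf of the tree, and the generator $t$ will connect these expanders at random.

\subsection{The actions}
Sending $s_j$ to $\sigma_j$ defines a homomorphism $F\to S_N*\langle t\rangle$. The image of $w\in F$ has a reduced form
\begin{equation}\label{reduced}
\gamma_\ell\, t^{e_\ell}\cdots \gamma_1t^{e_1}\gamma_0,\qquad \gamma_j\in S_N,\quad e_j=\pm1,
\end{equation}
where $\gamma_j\neq1$ whenever $e_{j+1}=-e_j$. The number $\ell$ is at most the word length of $w$. By a diagonal argument, we fix once and for all a sequence of integers $N\to\infty$ along which, for every $w$, this number is eventually equal to a constant $\ell(w)$. Note that $\ell(t)=1$.

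Let $G$ and $T$ be as in the introduction, and let $G_j\leq G$ be the stabilizer of the zero string of length $j$. In particular $G_0=G$, and $K=G_k$ is the stabilizer of the leaf $o=(0,\dots,0)$. For large $N$, embed $K$ in $S_N$ and set
\[
\Omega_N=(S_N\times G)/K,
\]
where $K$ multiplies both factors on the right. The groups $S_N$ and $G$ act on the left, freely and commuting with each other. The map
\[
\beta:\Omega_N\to T,\qquad \beta[\gamma,g]=g o,
\]
is $G$-equivariant, and its fibres are the $S_N$-orbits. Let $s_j$ act as $\sigma_j$, and put $U=\beta^*\R^T$ and $U_i=\beta^*V_i$. The $s_j$ fix $U$ pointwise, and Theorem \ref{kassabov} gives
\begin{equation}\label{fibregap}
\sum_{j=1}^r|\rho(s_j)v-v|^2\geq\kappa_0|v|^2\quad\text{for }v\perp U .
\end{equation}

It remains to define the action of $t$. Fix parameters
\[
1=p_0\geq p_1\geq\dots\geq p_k>p_{k+1}=0 .
\]
Let $X=G\backslash\Omega_N=S_N/K$, and choose in each orbit $x\in X$ a point $\omega_x$ with $\beta(\omega_x)=o$. Let $\pi$ be a uniformly random permutation of $X$. Independently for each $x$, and independently of $\pi$, choose $j\in\{0,\dots,k\}$ with probability $p_j-p_{j+1}$ and then choose $g_x$ uniformly in $G_j$. Set
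\[
t(g\,\omega_x)=g\,g_x\,\omega_{\pi(x)}.
\]
This is a permutation of $\Omega_N$ commuting with $G$, so $G$ acts freely on $M_{\Omega_N}$ by deck transformations.

For a unit vector $u\in U_i$ put $\psi_{N,i}(w)=\langle\rho(w)u,u\rangle$. This does not depend on $u$, because an invariant quadratic form on a real irreducible representation is a multiple of the squared norm.

\begin{lemma}\label{limit}
The permutations $t$ can be chosen so that $\psi_{N,i}(w)\to p_i^{\ell(w)}$ for all $w\in F$ and all $i$.
\end{lemma}

\begin{proof}
Since $F$ is countable, it suffices to prove convergence in probability for fixed $w$ and $i$. Take $v\in V_i$ of mean square one on $T$. Then $\psi_{N,i}(w)$ is the average of $v(\beta(\omega))\,v(\beta(w\omega))$ over $\omega\in\Omega_N$. To compute its first two moments, follow the word \eqref{reduced} from two independent uniform points of $\Omega_N$, and project the two paths to $X$.

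We claim that with probability $1-o(1)$, the $2\ell$ edges $(x,\pi(x))$ crossed by the paths are distinct. Reveal $\pi$ only as it is needed. Call the two starting points, and the endpoints of the $t^{\pm1}$-steps, \emph{arrivals}. From an arrival $x$ the path moves to $\gamma_jx$ and then takes its next $t^{\pm1}$-step, if there is one. When a step crosses an edge not yet revealed, its endpoint is uniform among at least $|X|-2\ell$ points. Moreover, an element $\gamma\neq1$ of $S_N$ has at least $N-1$ conjugates, so it fixes a proportion at most $|K|/(N-1)$ of $X$.

Thus, as long as all edges have been new, the following holds with probability $1-o(1)$: the sets $\{x,\gamma_jx\}$ attached to different arrivals are disjoint, and $\gamma_jx\neq x$ whenever $\gamma_j\neq1$. In that event the next edge is new as well. Indeed, the only revealed edge which can contain $\gamma_jx$ is the one just crossed. This requires $\gamma_j=1$, and then $e_{j+1}=e_j$, so the path does not turn back. The claim follows by induction on the steps.

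The projected paths do not depend on the labels $g_x$. Condition on these paths, and suppose that their edges are distinct. The two initial values of $\beta$ are independent and uniform, and the letters $\gamma_j$ do not change $\beta$. Each letter $t^{\pm1}$ uses a fresh label, and $g_x^{-1}$ has the same law as $g_x$. Hence, with probability $p_j-p_{j+1}$, it replaces the current leaf by a uniformly random leaf with the same first $j$ entries. The values of $\beta$ along the two paths are therefore independent Markov chains with transition operator
\[
P=\sum_{j=0}^k(p_j-p_{j+1})\Pi_j,
\]
where $\Pi_j$ is the orthogonal projection to $V_0\oplus\dots\oplus V_j$. On $V_i$ we have $P=p_i$. It follows that $\psi_{N,i}(w)$ has mean $p_i^{\ell}+o(1)$ and second moment $p_i^{2\ell}+o(1)$, and Chebyshev's inequality completes the proof.
\end{proof}

\subsection{The position of the eigenvalues}
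Choose the actions as in Lemma \ref{limit}. Let $\nu_{N,i}$ be the spectral measure of $Ju$, for a unit vector $u\in U_i$; its mass is at most one. Unfolding the heat kernel gives, for $\tau>0$,
\[
\int e^{-\tau\lambda}\,d\nu_{N,i}(\lambda)=\sum_{w\in F}\psi_{N,i}(w)\,\theta_\tau(w),\qquad
\theta_\tau(w)=\int_{\widetilde M}\chi(x)\,(e^{-\tau\Delta}\chi)(w^{-1}x).
\]
The numbers $\theta_\tau(w)$ are non-negative and have sum one. By dominated convergence and the continuity theorem for Laplace transforms, $\nu_{N,i}$ converges vaguely on $[0,\infty)$ to $\nu_{p_i}$, where $\nu_p$ is determined by
\begin{equation}\label{laplace}
\int e^{-\tau\lambda}\,d\nu_p(\lambda)=\sum_{w\in F}p^{\ell(w)}\theta_\tau(w).
\end{equation}
The point of this formula is that $\nu_p$ depends neither on the tree nor on the level $i$. It also shows that $\nu_p$ is vaguely continuous in $p$, and that $\nu_1$ is the unit mass at $0$.

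Let $\delta,\eta$ be given by Lemma \ref{small} for $\kappa_0$. Put $p_*=1-\eta/4$, and assume from now on that $p_k\geq p_*$. For large $N$ we have $\E(u)=2-2\psi_{N,i}(t)\leq\eta$. By \eqref{fibregap} and Lemma \ref{small}, the eigenfunctions of $M_{\Omega_N}$ with eigenvalue below $\delta$ span a representation
\begin{equation}\label{lowspace}
W_0\oplus W_1\oplus\dots\oplus W_k,\qquad W_i\cong V_i,
\end{equation}
and $\Delta$ acts on $W_i$ by a scalar $\mu_{N,i}$. Here $W_0$ consists of the constants.

The restriction of $\nu_{N,i}$ to $[0,\delta)$ is a single atom, located at $\mu_{N,i}\in[0,\delta/2]$ and of mass between $1/2$ and $1$. Measures of this form are closed under vague limits, and the location of the atom is continuous on them. Thus for $p\in[p_*,1]$ the restriction of $\nu_p$ to $[0,\delta)$ is an atom at a point $\mu(p)\leq\delta/2$, the function $\mu$ is continuous, $\mu(1)=0$, and
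\[
\mu_{N,i}\to\mu(p_i).
\]

We check that $\mu(p_*)>0$. Take $k=1$ and $p_1=p_*$, and let $v$ belong to the $V_1$-isotypic part of $\R^{\Omega_N}$. Write $v=v'+v''$ with $v'\in U_1$ and $v''\perp U$. Then $\kappa_0|v''|^2\leq\E(v)$ by \eqref{fibregap}, while
\[
\sqrt{2-2\psi_{N,1}(t)}\;|v'|=|\rho(t)v'-v'|\leq\sqrt{\E(v)}+2|v''| .
\]
As $\psi_{N,1}(t)\to p_*<1$, we get $\E(v)\geq\kappa|v|^2$ for large $N$, with $\kappa>0$ independent of $N$. The isotypic part is a representation of $F$. Applying Lemma \ref{small}(a) to it, with $U=0$, bounds $\mu_{N,1}$ away from zero.

Finally set $c=\mu(p_*)$, which is independent of the tree. Given $0<a_1<\dots<a_k<c$, let $p_i$ be the largest solution of $\mu(p)=a_i$ in $[p_*,1]$. By the intermediate value theorem these solutions exist and satisfy $p_1>\dots>p_k$. For large $N$ the numbers $\mu_{N,1}<\dots<\mu_{N,k}$ lie in $(0,c)$ and are within $\varepsilon$ of the $a_i$. By \eqref{lowspace} there are no other eigenvalues in $(0,c)$, and the eigenvalue $0$ is simple. Hence $M'=M_{\Omega_N}$ is connected, and Claim \ref{treeclaim} follows.

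\begin{remark}\label{form}
If a surjection from $\pi_1(M)$ to the free group of rank $r+1$ is given, the cover in Theorem \ref{covers} is $M_\Omega$ for a transitive action of that group, namely on $\Omega=H\backslash\Omega_N$.
\end{remark}

\section{Coexact $1$-forms in dimension three}\label{coexact}

Up to bounded factors, the small coexact eigenvalues of the covers $Y_\Omega$ of a three-manifold $Y$ are determined by the module $H_1(Y;\Z[F])$. We will prescribe this module by surgery, and so obtain well separated clusters of eigenvalues. A symmetry will then force each cluster to be a single eigenvalue.

\subsection{Prescribing the homology}
Write $h\mapsto h^*$ for the involution of $\Z[F]$ induced by inversion. We need the following hyperbolization theorem, which goes back to Kawauchi's imitation theory.

\begin{thm}[\cite{Kaw}; see also \cite{AKMR}]\label{imitation}
For every closed connected oriented three-manifold $Z$ there are a closed oriented hyperbolic three-manifold $Y$ and a map $Y\to Z$ inducing an isomorphism on homology with coefficients in $\Z[\pi_1(Z)]$.
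\end{thm}

\begin{lemma}\label{surgery}
Given $h_1,\dots,h_k\in\Z[F]$, there are a closed oriented hyperbolic three-manifold $Y$ and a surjection $\pi_1(Y)\to F$ such that $H_1(Y;\Z[F])$ is presented by the diagonal matrix with entries $h_i+h_i^*$.
\end{lemma}

\begin{proof}
We use the standard realization of Hermitian matrices by surgery. Let $Z_0$ be a connected sum of copies of $S^1\times S^2$ with fundamental group $F$. A framed link with null-homotopic components lifts to the universal cover, where linking numbers are defined, and so has a linking matrix over $\Z[F]$. Start with a $k$-component unlink in a ball. Pushing a finger of the $i$th component along a loop $w\neq1$, and clasping it with the same component, adds $\pm(w+w^{-1})$ to the $i$th diagonal entry and leaves the other entries unchanged. Changing the framing adds an integer. We can therefore obtain the diagonal matrix with entries $h_i+h_i^*$.

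Let $Z$ be the result of surgery on this link. Meridians and longitudes are trivial in $F$, so $\pi_1(Z)$ surjects onto $F$. The lifted components are null-homologous, so the first homology of the lifted link complement is the free $\Z[F]$-module on the meridians. The surgery imposes the relations given by the linking matrix.

Now apply Theorem \ref{imitation}. The map $Y\to Z$ is surjective on fundamental groups, by the isomorphism in degree zero. It induces a homotopy equivalence of free chain complexes over $\Z[\pi_1(Z)]$, and hence also over $\Z[F]$.
\end{proof}

\subsection{From homology to eigenvalues}
Cover $Y$ by the balls of a sufficiently small radius $\varrho$ centred at a maximal $\varrho$-separated set. The nerve $\mathcal N$ is homotopy equivalent to $Y$, and it lifts to every finite cover. The following is a special case of Mantuano's discretization theorem, whose constants depend only on the dimension, the local geometry and $\varrho$.

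\begin{thm}[\cite{Man}]\label{mantuano}
For every connected finite cover of $Y$, the $j$th positive eigenvalue of the Hodge Laplacian on $1$-forms and the $j$th positive eigenvalue of the combinatorial Laplacian on $1$-cochains of the lifted nerve agree up to a factor independent of $j$ and of the cover, whenever the latter eigenvalue is defined.
\end{thm}

Let $\partial_j:C_j\to C_{j-1}$ be the boundary maps of the $F$-cover of $\mathcal N$, viewed as matrices over $\Z[F]$. For the cover $Y_\Omega$, the positive combinatorial eigenvalues in Theorem \ref{mantuano} are the squares of the non-zero singular values of $\rho(\partial_1)$ and $\rho(\partial_2)$, where $\rho$ is the representation on $\R^\Omega$.

By Fitting's theorem \cite{Fit}, two finite presentation matrices of the same module differ, after adjoining identity blocks and trivial relations, by multiplication on both sides by invertible matrices. The image under $\rho$ of a fixed matrix over $\Z[F]$ has norm bounded independently of $\rho$. Hence the ordered lists of non-zero singular values of the two enlarged matrices agree up to a factor independent of $\rho$. The enlargement only adds singular values equal to $1$.

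The cokernel of $\partial_1$ is $\Z$, which is also presented by the relations $s-1$, $s\in S$. The image of $\partial_1$ is projective, being a submodule of a free $\Z[F]$-module with quotient $\Z$; more precisely, contracting a maximal tree of $\mathcal N$ identifies it with the sum of a free module and the augmentation ideal, which is itself free. Hence the cokernel of $\partial_2$ is the direct sum of $H_1(Y;\Z[F])$ and a free module. We conclude the following.

\begin{lemma}\label{singular}
Let $Y$ be as in Lemma \ref{surgery}, and consider finite $F$-sets $\Omega$, of cardinality tending to infinity, on which $\E(v)\geq\kappa|v|^2$ for all $v$ of mean zero, with $\kappa>0$ fixed. Let $\lambda_j$ be the $j$th positive eigenvalue on $1$-forms of $Y_\Omega$. Let $\xi_j$ be the $j$th smallest non-zero singular value of $\bigoplus_i\rho(h_i+h_i^*)$, or $\infty$ if there is none. Then there is $C=C(Y,\kappa)$ such that, for each $j$ and all large enough $\Omega$,
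\[
C^{-1}\min(\xi_j^2,1)\leq\min(\lambda_j,1)\leq C\min(\xi_j^2,1).
\]
\end{lemma}

\subsection{Proof of the second part of Theorem \ref{main}}
Let $A=\prod_iS_{m_i^*+1}$, and let $A_i\leq A$ be the stabilizer of a point for the natural action of the $i$th factor. Then $\R^{A/A_i}=\R\oplus V_i^*$, with $V_i^*$ irreducible and non-trivial of dimension $m_i^*$. We take $F=F_1*F_2*F_3$, with the three free factors chosen as follows.
\begin{itemize}
\item $F_1$ surjects onto $A$. Let $b_i\in\Z[F_1]$ be a lift of $\sum_{g\in A_i}(1-g)+\sum_{g\in A}g$. For a subgroup $B\leq A$, this element acts on $\R^{A/B}$ as a symmetric operator with non-negative integer eigenvalues. Its kernel consists of the $A_i$-invariant functions of mean zero, and has dimension
\[
d_i(B)=|A_i\backslash A/B|-1 .
\]
\item $F_2$ has basis $s_1,\dots,s_r,t,t'$ and acts on $D_N=\{1,\dots,N\}\times\{\pm1\}$. Here $s_j$ acts by $\sigma_j$ on the first coordinate, $t$ exchanges the two points $(1,\pm1)$, and $t'$ changes all signs. Let $L_2=\sum_s(2-s-s^{-1})$, summed over the generators other than $t'$. The kernel of $L_2$ on $\R^{D_N}$ consists of the constants. Testing on the sign function shows that the next eigenvalue $\alpha_N$ is at most $4/N$, and by Theorem \ref{kassabov} the remaining ones are at least $\kappa_0$. When $t'$ is included in the sum, all positive eigenvalues are at least $\kappa_0$.
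\item $F_3$ has rank $r+1$. Let $L_3=\sum_s(2-s-s^{-1})$, summed over its basis.
\end{itemize}
Let $Y$ be given by Lemma \ref{surgery} for the elements
\[
h_i=b_i+L_2^{\,k+1-i}+L_3 .
\]
For a finite transitive $F_3$-set $\Omega$, let $Y_N$ be the cover associated with $A\times D_N\times\Omega$, where each free factor acts on its own coordinate. It is a closed connected hyperbolic three-manifold, on which $A$ acts by deck transformations through right multiplication. The quotient $Y_N/B$ is associated with $A/B\times D_N\times\Omega$.

We first choose $\Omega$. On the orthogonal complement of $\R^\Omega$ in $\R^{A\times D_N\times\Omega}$, the generators of $F_1*F_2$ give $\E(v)\geq\kappa|v|^2$, with $\kappa>0$ independent of $N$ and $\Omega$. By Lemma \ref{small}(a), there is $\delta>0$, also independent of $N$ and $\Omega$, such that $Y_N$ and $Y_\Omega$ have the same spectrum on functions below $\delta$. By Theorem \ref{covers} and Remark \ref{form}, applied to $\pi_1(Y)\to F\to F_3$, we can fix $\Omega$ so that the first $k$ distinct positive eigenvalues of $Y_\Omega$ are less than $\delta$ and have multiplicities $m_1,\dots,m_k$. The same is then true of every $Y_N$.

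Now let $N\to\infty$. The three summands of $h_i$ act as non-negative symmetric operators on different factors of $\R^{A/B}\otimes\R^{D_N}\otimes\R^\Omega$. The positive spectrum of $\rho(h_i+h_i^*)=2\rho(h_i)$ therefore consists of $2\alpha_N^{k+1-i}$, with multiplicity $d_i(B)$, and of eigenvalues bounded below independently of $N$. Since $\Omega$ is fixed, Lemma \ref{singular} applies. It gives a constant $C$ such that, for large $N$ and every $B\leq A$, the intervals
\[
I_i=\big[C^{-1}\alpha_N^{2(k+1-i)},\,C\alpha_N^{2(k+1-i)}\big],\qquad i=1,\dots,k,
\]
are disjoint and in increasing order, $Y_N/B$ has exactly $d_i(B)$ eigenvalues on $1$-forms in $I_i$ counted with multiplicity, and its other positive eigenvalues are at least $C^{-1}$. The eigenvalues in the $I_i$ tend to zero, while the first positive eigenvalue on functions does not. They are therefore coexact.

It remains to see that each cluster is a single eigenvalue. As in Lin and Lipnowski's study of the Seifert--Weber space \cite{LL}, we exclude the trivial representation by means of the spectrum of the quotient. Let $W_i^*$ be the sum of the eigenspaces on $1$-forms of $Y_N$ with eigenvalue in $I_i$. Its subspace of $B$-invariants has dimension $d_i(B)$, and
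\[
d_i(A)=0,\qquad d_i(A_i)=1,\qquad d_i(\{1\})=m_i^* .
\]
The second equality and Frobenius reciprocity give a non-zero equivariant map $\R\oplus V_i^*\to W_i^*$. By the first, this map vanishes on $\R$, so $W_i^*$ contains $V_i^*$. By the third, $W_i^*\cong V_i^*$. Hence the Laplacian is scalar on $W_i^*$, and the $i$th distinct coexact eigenvalue of $Y_N$ has multiplicity exactly $m_i^*$. This completes the proof of Theorem \ref{main}.

\section{The affine group and the growth of multiplicities}\label{affine}

To prove Theorem \ref{growth} we apply Lemma \ref{small} to the affine group $G=\F_q\rtimes\F_q^\times$. This group was used by Haiman, Schildkraut, Zhang and Zhao \cite{HSZZ} to obtain the same order of growth for graphs of bounded degree. It is doubly transitive on $\F_q$, so $\R^{\F_q}=\R\oplus V$ with $V$ irreducible of dimension $q-1$.

Let $N\geq8\log q$. Following Alon and Roichman \cite{AR}, choose $z_1,\dots,z_N\in\F_q^\times$ such that
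\begin{equation}\label{bias}
\frac1N\sum_{x=1}^N\mathrm{Re}\,\zeta(z_x)\leq\frac12
\end{equation}
for every non-trivial character $\zeta$ of $\F_q^\times$. Such a choice exists because, by Hoeffding's inequality, independent uniform elements violate \eqref{bias} for a given $\zeta$ with probability at most $e^{-N/8}\leq1/q$.

Take $S=\{s_1,\dots,s_r,t,t'\}$ and $\Omega=\F_q\times\F_q^\times\times\{1,\dots,N\}$, with
\[
s_j(y,z,x)=(y,z,\sigma_jx),\qquad t'(y,z,x)=(y,zz_x,x),\qquad
t(y,z,x)=\begin{cases}(y+z,z,x)&x=1,\\(y,z,x)&x\neq1.\end{cases}
\]
These permutations commute with the action $(y,z,x)\mapsto(ay+b,az,x)$ of $G$. Let $U\cong\R\oplus V$ be the space of functions of $y$ alone.

Given $v\perp U$, write $v=v'+v''$, where $v'$ is the average of $v$ over $x$. Theorem \ref{kassabov} gives $\kappa_0|v''|^2\leq\E(v)$. For each $y$, the function $v'$ has mean zero in $z$, so expanding it in characters and using \eqref{bias} yields
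\[
|v'|\leq|\rho(t')v'-v'|\leq\sqrt{\E(v)}+2|v''| .
\]
Thus the hypothesis of Lemma \ref{small} holds with an absolute constant $\kappa$. The same estimates show that a function fixed by $t'$ and the $s_j$ lies in $U$. If it is also fixed by $t$, it is constant, so $M_\Omega$ is connected.

For a unit vector $u\in U$ we have $\E(u)=|\rho(t)u-u|^2\leq4/N$. Take $N=\lceil\max(8\log q,4/\eta)\rceil$. By Lemma \ref{small}, the eigenfunctions of $M_\Omega$ with eigenvalue below $\delta$ span a copy of $\R\oplus V$. The first positive eigenvalue therefore has multiplicity $q-1$, while the degree of the cover is $q(q-1)N$. This proves Theorem \ref{growth}.

\begin{remark}
Up to the logarithm, this is all that one irreducible representation can give. If $V$ is a complex irreducible representation of a finite group $G$ and $m=\dim V^H$, then $m^2\leq m\dim V\leq[G:H]$. This does not bound multiplicities arising in other ways.
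\end{remark}

\end{document}
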